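\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathbf d}
\newcommand{\td}{\widetilde{\mathbf d}}
\newcommand{\tv}{\widetilde v}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The threshold dimension for bubble trees]{The threshold dimension for
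bubble trees and finite-time bubbling in the radial energy-critical
Ginzburg--Landau and polyharmonic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider radial $\dot H^k(\R^n)$-bounded solutions of
$u_t=z(-(-\Delta)^ku+|u|^{4k/(n-2k)}u)$, where $k\geq1$, $n>2k$ and $\Re z>0$.
We prove soliton resolution and show that the dynamics change at $n=6k$.
If $n<6k$, no solution carries more than one bubble, and finite-time type II
blow-up occurs. If $n\geq6k$, all these solutions are global, and bubble trees
of every height occur. This dichotomy was known only for the real second-order
heat equation. Here it is obtained for the complex Ginzburg--Landau equation
and for polyharmonic heat equations of every order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the energy-critical parabolic equation
\begin{equation}\tag{GL$_k$}\label{eq:GL}
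u_t=z\big(-(-\Delta)^ku+|u|^{\frac{4k}{n-2k}}u\big),\qquad
u:[0,T_+)\times\R^n\to\C,
\end{equation}
with integers $k\geq1$, $n>2k$ and a coefficient $z\in\C$ such that $\Re z>0$.
After rescaling time, $|z|=1$. For $k=1$ this is the complex Ginzburg--Landau
equation, and for $k\geq2$, $z=1$ it is the polyharmonic heat equation. A
comparison principle is available only for real solutions with $k=z=1$.

Theorems~\ref{thm:low} and \ref{thm:high} determine, for all $k$, $n$ and $z$,
how many bubbles a radial solution with bounded energy norm can form and
whether it can form them in finite time.

\subsection{The equation and the main results}

Put
\[
D=\frac{n-2k}2,\qquad p=\frac{n+2k}{n-2k}=1+\frac{2k}D .
\]
The flow dissipates the energy
$\frac12\|u\|_{\dot H^k}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}$. Both the equation
and the energy are invariant under phase rotations and under
$u\mapsto\lambda^{-D}u(\lambda^{-2k}t,\lambda^{-1}\cdot)$. The Cauchy problem is
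locally well-posed in $\dot H^k$ (Section~\ref{sec:prelim}), and $T_+$ always
denotes the maximal time of existence. We call a solution \emph{bounded} if
\[
\sup_{0\leq t<T_+}\|u(t)\|_{\dot H^k}<\infty .
\]
The nonzero radial stationary solutions in $\dot H^k$ are the \emph{bubbles}
$e^{i\vt}W_\lambda$, where
\[
W(r)=c_0(1+r^2)^{-D},\qquad W_\lambda(r)=\lambda^{-D}W(r/\lambda),
\]
and $c_0>0$ is chosen so that $(-\Delta)^kW=W^p$.

For real solutions with $k=z=1$ the picture is now known. Aryan \cite{Aryan}
proved that bounded radial solutions resolve into bubbles. K.~Kim and Merle
\cite{KM} for $n\geq7$, and Jeong and T.~Kim \cite{JK} for $n=6$, proved that
these solutions are global and classified their scales. Bubble trees of every
height exist in those dimensions \cite{dPMW-tower,JK}. For $n=3,4,5$, T.~Kim
\cite{Kim} showed that at most one bubble appears, and finite-time bubbling was
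predicted in \cite{FHV} and constructed in \cite{Schweyer,dPMW-5,dPMWZZ}.

Much less is known otherwise. For the complex Ginzburg--Landau equation, Yin
\cite{Yin} proved the radial soliton resolution, without restricting the number
of bubbles. For $k=2$, Galaktionov \cite{Gal} gave a formal construction of
blow-up along the family $W_\lambda$. We are not aware of an earlier resolution
theorem for $k\geq2$, or of a rigorous construction of finite-time bubbling or
bubble trees for \eqref{eq:GL} when $(k,z)\neq(1,1)$.

\begin{thm}[Low dimensions]\label{thm:low}
Let $2k<n<6k$, and let $u$ be a bounded radial solution of \eqref{eq:GL}.

\emph{(Finite-time blow-up case)} If $T_+<\infty$, there are $u^*\in\dot H^k$
and continuous $\lambda(t)>0$, $\vt(t)\in\R$ with
\[
\|u(t)-u^*-e^{i\vt(t)}W_{\lambda(t)}\|_{\dot H^k}
+\frac{\lambda(t)^{2k}}{T_+-t}\to0\quad\text{as }t\to T_+ .
\]

\emph{(Global case)} If $T_+=\infty$, then $u(t)\to0$ in $\dot H^k$, or there
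are continuous $\lambda(t)>0$, $\vt(t)\in\R$ with
\[
\|u(t)-e^{i\vt(t)}W_{\lambda(t)}\|_{\dot H^k}+\frac{\lambda(t)^{2k}}t\to0
\quad\text{as }t\to\infty .
\]

\emph{(Existence)} There is a bounded radial solution with smooth initial datum
and $T_+<\infty$.
\end{thm}

This blow-up is of type II, because
$\|u(t)\|_{L^\infty}\gtrsim\lambda(t)^{-D}\gg(T_+-t)^{-1/(p-1)}$.

\begin{thm}[High dimensions]\label{thm:high}
Let $n\geq6k$.

\emph{(Global existence)} Every bounded radial solution of \eqref{eq:GL} has
$T_+=\infty$.

\emph{(Existence of bubble trees)} For every $N\geq1$ there are a bounded radial
solution with smooth initial datum and continuous $\lambda_l(t)>0$,
$\vt_l(t)\in\R$ with
\[
\Big\|u(t)-\sum_{l=1}^Ne^{i\vt_l(t)}W_{\lambda_l(t)}\Big\|_{\dot H^k}
+\sum_{l=2}^N\frac{\lambda_l(t)}{\lambda_{l-1}(t)}\to0\quad\text{as }t\to\infty .
\]
\end{thm}

Thus, among bounded radial solutions, bubble trees exist exactly when $n\geq6k$,
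and finite-time blow-up exists exactly when $n<6k$. The threshold is $n=6$ for
the complex Ginzburg--Landau equation and $n=12$ for the biharmonic heat
equation.

\subsection{Discussion of the results}

\begin{rem}[Method and related techniques]
We use modulation analysis, and we correct the modulation parameters by
projections of the remainder on the symmetry directions, as in \cite{CMR,KM}.
Two devices are taken from T.~Kim \cite{Kim}. In low dimensions we look only at
the two innermost bubbles, and for $n\leq4k$ we test the equation against a
symmetry direction normalized so that its leading tail does not depend on the
parameters. For $n>4k$ the main new step is to cut the solution off at an
intermediate radius and to prove that the truncated solution dissipates very
little energy. The pointwise bound behind this step is a parabolic counterpart
of the estimates of Robert \cite{Robert}, and the selection of times is a
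variant of the doubling argument of \cite{PQS}. The existence statements combine
a Bahri--Coron type energy expansion \cite{BC} with topological shooting
(compare \cite{CMM}).
\end{rem}

\begin{rem}[Scope]
We do not determine the asymptotic laws of the scales or the phases. For
$k=z=1$ our theorems reprove known statements, and \cite{KM,JK} give much finer
information. Boundedness cannot be dropped from the global existence statement:
for $k=z=1$ and $n=6$ there is even type II blow-up with unbounded $\dot H^1$
norm \cite{Harada}.
\end{rem}

\begin{rem}[Other equations]
Finite-time bubble trees for the corotational harmonic map heat flow on the disk
were excluded by van der Hout \cite{Hout}, using the maximum principle.
Two-bubble solutions of the biharmonic Schr\"odinger equation, which corresponds
to $k=2$ and $\Re z=0$, were constructed for $n\geq13$ in \cite{CHM}. Our
arguments need $\Re z>0$.
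\end{rem}

\subsection{Statement of soliton resolution}

Both theorems rest on the following decomposition. For $k=1$ it is due to
\cite{Aryan,Yin}, who adapted the method of Jendrej and Lawrie \cite{JL}. We
give a short proof that works for all $k$.

\begin{thm}[Soliton resolution]\label{thm:res}
Let $n>2k$, and let $u$ be a bounded radial solution of \eqref{eq:GL}. Put
$\tau(t)=T_+-t$ if $T_+<\infty$, and $\tau(t)=t$ otherwise. There are $N\geq0$,
$u^*\in\dot H^k$ and continuous $\lambda_l(t)>0$, $\vt_l(t)\in\R$ such that, as
$t\to T_+$,
\[
\Big\|u(t)-u^*-\sum_{l=1}^Ne^{i\vt_l(t)}W_{\lambda_l(t)}\Big\|_{\dot H^k}
+\sum_{l=2}^N\frac{\lambda_l(t)}{\lambda_{l-1}(t)}
+\frac{\lambda_1(t)^{2k}}{\tau(t)}\to0 .
\]
The scale terms are omitted when $N=0$. If $T_+<\infty$ then $N\geq1$, and if
$T_+=\infty$ then $u^*=0$.
\end{thm}

\subsection{Strategy of the proof}

Note that $n<6k$ means $D<2k$. Consider a small bubble $e^{i\vt}W_\lambda$ on a
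background whose value at the origin is $b$. Their interaction energy is a
negative multiple of $\lambda^D\Re(e^{i\vt}\bar b)$. When $D>k$ this suggests
the law
\begin{equation}\label{eq:formal}
\lambda^{2k}A\dot q=\nabla\cG(q),\qquad q=(\log\lambda,\vt),\qquad
\cG(q)=\mathrm{const}\cdot\lambda^D\Re(e^{i\vt}\bar b),
\end{equation}
where $A$ is a constant matrix with positive definite symmetric part. Its
natural time scale is $\lambda^{2k-D}$.

If $D<2k$ and $b\neq0$, this time scale is short, and \eqref{eq:formal} has no
maximal orbit on which $\lambda$ is bounded. So a bubble cannot stay
concentrated for a unit time inside a bubble of size one, and there are no
trees. If $D\geq2k$, the outermost scale hardly moves on a dyadic time interval
before $T_+$, which is incompatible with $\lambda_1^{2k}\ll T_+-t$.

To justify \eqref{eq:formal} we must differentiate a slowly decaying test
function in time. For $k\geq2$ its subleading tails decay slowly too, and the
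global energy dissipation is too weak to control the resulting error in general.
We therefore work near a time at which $\lambda$ is almost maximal, with value
$\Lambda$. There the solution is close to $b$ at a radius $R$ with
$\sqrt\Lambda\ll R\ll1$. Cutting it off at $R$ produces a forcing term of
$L^2$ size $R^{D-k}$. The dissipation of the truncated solution is then
polynomially small, which suffices. For $D\leq k$ a direct argument applies.

Finally, a degree argument produces, in every dimension, a solution that stays
near an $N$-bubble during its whole lifespan. By the rigidity just described,
for $N\geq2$ this solution blows up in finite time if $n<6k$, and it is a global
$N$-bubble tree if $n\geq6k$.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{itemize}
\item We write $f(w)=|w|^{p-1}w$ and $m=\min\{D,2k\}$. Implicit constants may
depend on $k,n,z$, the number of bubbles and the $\dot H^k$ bound.

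\item For radial $u$ put $x=\log r$ and $v=r^Du$. Then
$(-\Delta)^ku=r^{-D-2k}Pv$, where
$P=\prod_{\nu=0}^{k-1}((D+2\nu)^2-\partial_x^2)$, and \eqref{eq:GL} becomes
\begin{equation}\label{eq:v}
e^{2kx}v_t=z\T(v),\qquad \T(v)=-Pv+f(v),\qquad x\in\R .
\end{equation}
Scaling acts by $v\mapsto v(t_0+e^{2kx_0}t,x+x_0)$.

\item Let $\la h_1,h_2\ra=\Re\int_\R h_1\bar h_2\,dx$ and
$\|v\|^2=\la Pv,v\ra$. This is an equivalent norm on $H^k=H^k(\R;\C)$. Up to the
factor $|\mathbb S^{n-1}|$, the quantities $\|v\|^2$, $\int|v|^{p+1}$ and
$\|e^{kx}v\|_{L^2}^2$ equal $\|u\|_{\dot H^k}^2$, $\int|u|^{p+1}$ and
$\|u\|_{L^2}^2$. Put
\[
E(v)=\tfrac12\|v\|^2-\tfrac1{p+1}{\textstyle\int}|v|^{p+1},\qquad
\dd(v)=\|e^{-kx}\T(v)\|_{L^2}.
\]

\item The function $W$ corresponds to $S(x)=c_0(2\cosh x)^{-D}$. Put
$\mm=\|S\|^2=\int S^{p+1}$. For $q=(y,\vt)\in\R^2$ let
$S_q=e^{i\vt}S(\cdot-y)$, $\lambda=e^y$ and $\psi_a=\partial_{q_a}S_q$,
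$a=1,2$. At $q=0$ these are $\Psi_1=-S'$ and $\Psi_2=iS$. We have
$|\psi_a|+|\nabla_q\psi_a|\lesssim e^{-D|x-y|}$ and
\begin{equation}\label{eq:tail}
\psi_a=\partial_{q_a}(c_0e^{i\vt}e^{Dy})\,e^{-Dx}\big(1+O(e^{-2(x-y)})\big),
\qquad x\geq y .
\end{equation}

\item The linearized operator is $\cH g=Pg-f'(S)g$, where
$f'(S)g=S^{p-1}(p\Re g+i\Im g)$. It is symmetric for $\la\cdot,\cdot\ra$, and
$\cH\Psi_a=0$.

\item For fixed $N$, let $\cN_\delta$ be the open set of $v\in H^k$ such that
$\|v-\sum_{l=1}^NS_{q_l}\|<\delta$ for some parameters with
$y_{l-1}-y_l>1/\delta$. For such parameters and $2\leq l\leq N$ put
\[
\mu_l=e^{y_l-y_{l-1}},\qquad \bar y_l=\tfrac12(y_l+y_{l-1}),\qquad
\cM={\textstyle\sum_{l=2}^N}\mu_l^D .
\]

\item Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$, and let $\chi_X=\chi(\cdot-X)$. For a cutoff $\eta$,
\begin{equation}\label{eq:F}
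\T(\eta v)=\eta\T(v)-F_\eta(v),\qquad
F_\eta(v)=[P,\eta]v+\eta f(v)-f(\eta v).
\end{equation}
The operator $[P,\eta]$ is antisymmetric and of order $2k-1$. With
$\kappa=2D\prod_{\nu=1}^{k-1}((D+2\nu)^2-D^2)>0$,
\begin{equation}\label{eq:kappa}
\int e^{\mp Dx}[P,\chi_X]e^{\pm Dx}dx=\pm\kappa,\qquad
\int e^{\pm Dx}[P,\chi_X]e^{\pm Dx}dx=0 .
\end{equation}
Indeed, write $P=P(\partial_x)$. The first integral is
$\int P(\partial_x\pm D)\chi\,dx=-P'(\pm D)$, and the second vanishes by
antisymmetry.
\end{itemize}

\subsection{Preliminary estimates}

By Plancherel's theorem, the solution of $u_t+z(-\Delta)^ku=h$ satisfies
\[
\|u\|_{L^\infty_t\dot H^k}+\|u\|_{L^2_t\dot H^{2k}}+\|u_t\|_{L^2_tL^2}
\lesssim\|u(0)\|_{\dot H^k}+\|h\|_{L^2_tL^2}.
\]
By interpolation and the embedding $\dot H^{k+k/p}\subset L^{2p}$, the left side
controls the spacetime $L^{2p}$ norm of $u$. A contraction in $L^{2p}$ therefore
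gives a unique maximal solution of \eqref{eq:GL} in
$C_t\dot H^k\cap L^2_{t,\mathrm{loc}}\dot H^{2k}$. It depends continuously on
the datum, and the existence time is bounded below on compact sets of data. For
$s<t$,
\begin{equation}\label{eq:energy}
E(v(s))-E(v(t))=\Re z\int_s^t\dd^2,\qquad
\|e^{kx}(v(t)-v(s))\|_{L^2}^2\leq(t-s)\int_s^t\dd^2,
\end{equation}
where $\dd=\dd(v(\cdot))$. For almost every $t$, we have
$v(t)\in H^{2k}(-\infty,X)$ for all $X$.

The Green function $\Gamma$ of $P$ is a linear combination of the functions
$e^{-(D+2\nu)|x|}$, and $|\Gamma^{(\alpha)}|\lesssim e^{-D|x|}$ for
$\alpha\leq2k-1$. If $0<\gamma<D$ and $\eps$ is small, summing a Neumann series
shows that for bounded $w$ and $h\geq0$,
\begin{equation}\label{eq:absorb}
|w|\leq e^{-D|\cdot|}*(\eps|w|+h)\quad\Longrightarrow\quad
|w|\lesssim e^{-\gamma|\cdot|}*h .
\end{equation}

Let $\mathrm{NL}(g)=f(S+g)-f(S)-f'(S)g$. For $|g|\leq1$ we have
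$|\mathrm{NL}(g)|\lesssim|g|^{\min\{2,p\}}$ and
$S|\mathrm{NL}(g)|\lesssim S^{\min\{1,p-1\}}|g|^2$, as one sees by treating
$|g|\leq S/2$ and $|g|>S/2$ separately. Since $\T(S+g)=-\cH g+\mathrm{NL}(g)$
and $(p-1)D=2k$,
\begin{equation}\label{eq:NL}
|\la\psi_a,\T(S_q+g)\ra|\lesssim\int e^{-m|x-y|}|g|^2dx
\qquad\text{if }\|g\|_{L^\infty}\leq1 .
\end{equation}

For real functions the next lemma is essentially contained in
\cite{Swanson,Robert,BWW}. We include a proof.

\begin{lem}[Stationary solutions and kernel]\label{lem:ode}
If $v\in H^k$ and $\T(v)=0$, then $v=0$ or $v=S_q$ for some $q$. If $\cH w=0$
and $e^{-\sigma|x|}w\in L^2$ for some $\sigma<D$, then $w$ is a real linear
combination of $\Psi_1$ and $\Psi_2$.
\end{lem}

\begin{proof}
Let $V\geq0$ be continuous and integrable, and let $w\neq0$ be a real solution
of $Pw=Vw$ with $e^{-\sigma|x|}w\in L^2$. By Levinson's theorem
\cite[Ch.~3, \S8]{CL}, at each end of $\R$ the solution and its first $2k-1$
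derivatives are asymptotic to those of $ce^{\nu x}$, where $c\neq0$ and $\nu$ is
a root of $P$. Hence they are $O(e^{-D|x|})$, the limit
$L(w)=\lim_{x\to-\infty}e^{-Dx}w$ exists, and $w$ has a finite number $s$ of
sign changes.

We claim that $L(w)\neq0$. Otherwise $e^{-Dx}w$ vanishes at both ends, so
$(\partial_x-D)w$ has at least $s+1$ sign changes by the mean value theorem.
Apply the other $2k-1$ factors $\partial_x-\nu$ of $P$ in turn. Each acts on a
function $h$ that tends to zero at both ends. Then $e^{-\nu x}h$ vanishes at one
end, and the number of sign changes does not drop. So $Pw=Vw$ has at least $s+1$
sign changes, which is impossible since $V\geq0$.

Thus $L$ is injective, and such solutions form a space of dimension at most one.
Taking $V=pS^{p-1}$ and $V=S^{p-1}$ proves the second assertion.

Let $v\neq0$ be stationary. It decays exponentially by \eqref{eq:absorb}. Taking
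$V=|v|^{p-1}$ shows that $\Re v$ and $\Im v$ are linearly dependent. After a
rotation and a translation, $v$ is real and $L(v)=L(S)$. Now $v-S$ solves the
linear equation with $V=\int_0^1p|S+s(v-S)|^{p-1}ds$, so $v=S$.
\end{proof}

Fix $Z_1,Z_2\in C_c^\infty((-1,1);\C)$ with
$\la Z_a,\Psi_{a'}\ra=\delta_{aa'}$. We impose the local orthogonality
conditions
\begin{equation}\label{eq:orth}
\la e^{i\vt}Z_a(\cdot-y),v-S_q\ra=0,\qquad a=1,2 .
\end{equation}
Suppose that $v$ is close to $S_{q_0}$ in $L^2(y_0-2,y_0+2)$. By the implicit
function theorem there is a unique $q$ near $q_0$ satisfying \eqref{eq:orth},
and it is a $C^1$ function of $v$ in that space. Along a solution, $q(t)$ is
therefore absolutely continuous. Differentiating \eqref{eq:orth} and using
\eqref{eq:v} gives
\begin{equation}\label{eq:qdot}
|\dot q|\lesssim\lambda^{-k}\|e^{-kx}\T(v)\|_{L^2(y-1,y+1)} .
\end{equation}

\begin{lem}[Coercivity]\label{lem:coer}
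\emph{(i)} Let $0\leq\sigma<D$ and $\omega=(1+e^{x-y})^{-\sigma}$. If
$v=S_q+g\in H^{2k}$ satisfies \eqref{eq:orth} and $\|g\|$ is small, then
\[
\sum_{\alpha\leq k}\|\omega\,\partial_x^\alpha g\|_{L^2}
\lesssim\|\omega\T(v)\|_{L^2}.
\]

\emph{(ii)} There is $c>0$ such that $\la f'(S)g,g\ra\leq(1-c)\|g\|^2$ whenever
$\la Pg,h\ra=0$ for $h=S,iS,S'$.
\end{lem}

\begin{proof}
(i) Take $q=0$. The term $\mathrm{NL}(g)$ can be absorbed, so it suffices to
prove the bound with $\cH g$ in place of $\T(v)$. We have
$g=\Gamma*(\cH g+f'(S)g)$ and $\omega(x)\leq e^{\sigma|x-x'|}\omega(x')$. So the
left side is at most
$C\|\omega\cH g\|_{L^2}+C\|\omega S^{p-1}g\|_{L^2}$, and the last term is
compact. If the bound failed, a normalized sequence would have a nonzero weak
limit $g$ with $\cH g=0$, $\omega g\in L^2$ and $\la Z_a,g\ra=0$. This
contradicts Lemma~\ref{lem:ode}.

(ii) The function $W$ maximizes $\|u\|_{L^{p+1}}/\|u\|_{\dot H^k}$
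\cite{Lieb,Swanson}. The second variation gives $p\int S^{p-1}g^2\leq\|g\|^2$
for real $g$ with $\la Pg,S\ra=0$. This handles $\Im g$, since $p>1$. Equality
forces $\cH g=0$, that is, $g\in\R S'$. The form $\int S^{p-1}g^2$ is compact on
$H^k$, so the inequality is uniformly strict when also $\la Pg,S'\ra=0$. This
handles $\Re g$.
\end{proof}

\section{Soliton resolution}

A \emph{profile} of a bounded sequence $h_j\in H^k$ is a nonzero weak limit of
translates of a subsequence. Suppose that every profile is a bubble. Subtract
bubbles one at a time, translating by a maximum point of the modulus of the
current remainder. Each step lowers the squared norm by $\mm+o(1)$, so the
process stops. Along a subsequence we obtain the usual profile decomposition
\begin{equation}\label{eq:profile}
\begin{gathered}
h_j=\sum_{l=1}^NS_{q_{l,j}}+g_j,\qquad y_{l-1,j}-y_{l,j}\to\infty,\qquad
\|g_j\|_{L^\infty}\to0,\\
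\|h_j\|^2=N\mm+\|g_j\|^2+o(1),\qquad \int|h_j|^{p+1}=N\mm+o(1).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:stat}
Let $v_j$ be solutions on $I_j=[t_j-e^{2kx_j},t_j]$, uniformly bounded in $H^k$,
with $\int_{I_j}\dd(v_j)^2\to0$. If $v_j(t_j,\cdot+x_j)\rightharpoonup\phi$,
then $\phi$ is zero or a bubble.
\end{lem}

\begin{proof}
By scaling, $t_j=x_j=0$. By \eqref{eq:energy}, $v_j(t)\rightharpoonup\phi$ for
every $t\in[-1,0]$, and the convergence is locally uniform in $x$. Also
$\int_{-1}^0\T(v_j)dt\to0$ in $L^2_{\mathrm{loc}}$. Hence $\T(\phi)=0$, and
Lemma~\ref{lem:ode} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
The energy is bounded below, so $\int_0^{T_+}\dd^2<\infty$. If $T_+<\infty$,
then by \eqref{eq:energy} $v(t)$ has a weak limit $v^*$, and we put
$v^\circ=v^*$. If $T_+=\infty$, put $v^*=0$ and $v^\circ=v(0)$. In both cases
\eqref{eq:energy} gives
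\begin{equation}\label{eq:L2}
\|e^{kx}(v(t)-v^\circ)\|_{L^2}^2=o(\tau(t)).
\end{equation}

\textbf{Step 1. Profiles.} Let $t_j\to T_+$ and
$(v(t_j)-v^*)(\cdot+x_j)\rightharpoonup\phi\neq0$. Suppose that
$e^{2kx_j}\gtrsim\tau(t_j)$ along a subsequence. Then \eqref{eq:L2} gives
$(v(t_j)-v^\circ)(\cdot+x_j)\rightharpoonup0$. If $T_+=\infty$ we also have
$x_j\to\infty$, so $v^\circ(\cdot+x_j)\rightharpoonup0$. In either case
$\phi=0$, a contradiction. Hence $e^{2kx_j}=o(\tau(t_j))$. Then
$v^*(\cdot+x_j)\rightharpoonup0$, and $\phi$ is a bubble by
Lemma~\ref{lem:stat}.

So \eqref{eq:profile} applies to $h_j=v(t_j)-v^*$. By weak convergence and the
Brezis--Lieb lemma,
\begin{equation}\label{eq:decouple}
\begin{aligned}
\|v(t_j)\|^2&=\|v^*\|^2+N\mm+\|g_j\|^2+o(1),\\
{\textstyle\int}|v(t_j)|^{p+1}&={\textstyle\int}|v^*|^{p+1}+N\mm+o(1).
\end{aligned}
\end{equation}

\textbf{Step 2. Independence of the sequence.} The limit points of the bounded
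continuous function $t\mapsto\int|v(t)|^{p+1}$ as $t\to T_+$ form an interval.
By \eqref{eq:decouple} they lie in a discrete set. So this function converges,
and $N$ does not depend on the sequence. Since $E(v(t))$ converges,
$\lim\|g_j\|$ does not depend on the sequence either.

\textbf{Step 3. The remainder vanishes.} Since $1/\tau$ is not integrable near
$T_+$, we can choose $t_j\to T_+$ with $\dd(v(t_j))^2\tau(t_j)\to0$. By
\eqref{eq:L2}, $\la\T(v(t_j)),v(t_j)-v^\circ\ra\to0$. Moreover
$\T(v(t_j))\rightharpoonup\T(v^*)$ in $H^{-k}$. This follows from weak
continuity if $T_+<\infty$, and from $\dd(v(t_j))\to0$ if $T_+=\infty$. Hence
$\la\T(v(t_j)),v(t_j)\ra\to\la\T(v^*),v^*\ra$, and \eqref{eq:decouple} gives
$\|g_j\|\to0$.

By Step 2 the remainder tends to zero along every sequence. Thus
$v(t)-v^*\in\cN_{o(1)}$, with $\lambda_1^{2k}=o(\tau)$. Near each bubble, $v^*$
and the other bubbles are small, so we may impose \eqref{eq:orth} on each
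$q_l(t)$. By uniqueness the resulting parameters, with the phases lifted to
$\R$, are absolutely continuous. Finally, if $T_+<\infty$ and $N=0$, then $v(t)$
converges in $H^k$ and the solution extends, a contradiction.
\end{proof}

From now on the parameters in Theorem~\ref{thm:res} satisfy \eqref{eq:orth}.

\section{Modulation analysis}\label{sec:mod}

In this section we prove the rigidity statements of Theorems~\ref{thm:low} and
\ref{thm:high}. After rescaling, both concern the following situation.

Let $\phi$ be zero or a bubble, and let $b=\lim_{x\to-\infty}e^{-Dx}\phi$. Then
$b=0$ only if $\phi=0$, and $\phi=be^{Dx}+O(e^{(D+2)x})$ for $x\leq0$, together
with derivatives. A \emph{concentrating sequence with $N\geq1$ bubbles and
background $\phi$} is a sequence of solutions $v=v_j$ of \eqref{eq:v} on
$[-2,2]$, uniformly bounded in $H^k$, with continuous parameters
$q_l=q_{l,j}(t)$ satisfying \eqref{eq:orth}, such that
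$\int_{-2}^2\dd(v_j)^2\to0$ and, uniformly in $t$,
\begin{equation}\label{eq:conc}
y_1\to-\infty,\qquad \cM\to0,\qquad
\Big\|v-\phi-\sum_{l=1}^NS_{q_l}\Big\|_{H^k(-\infty,X)}\to0
\quad\text{for every }X .
\end{equation}
We drop the index $j$, and $o(1)$ refers to $j\to\infty$. We write
$q=(y,\vt)=q_1$ and $\lambda=e^y$, and $\psi_a$ refers to this bubble.

\begin{prop}[Rigidity]\label{prop:rigid}
Consider a concentrating sequence.

\emph{(i)} If $D<2k$ and $N=1$, then $b=0$.

\emph{(ii)} If $D\geq2k$, $b=0$ and $\lambda(t)\leq\lambda(0)$ on $[0,2]$, then
$\lambda(1)/\lambda(0)\to1$.
\end{prop}

\subsection{The case $D\leq k$}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}(i) for $D\leq k$]
Fix a small $R=e^X$. Put $\tv=\chi_Xv=S_q+g$ and $F=F_{\chi_X}(v)$. For large
$j$, $\|g\|$ is small. We have $v\to\phi$ in $L^\infty_tH^k_{\mathrm{loc}}$ and
$\T(v)\to0$ in $L^2_tL^2_{\mathrm{loc}}$. By interior elliptic regularity,
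$v\to\phi$ in $L^2_tH^{2k}_{\mathrm{loc}}$. So in $L^2_{t,x}$,
\begin{equation}\label{eq:Flim}
F\to F_{\chi_X}(\phi)=b[P,\chi_X]e^{Dx}+O(R^{D+2})\mathbf 1_{[X,X+1]} .
\end{equation}
Let $\Theta=\lambda^{-D}(\beta_1\psi_1+\beta_2\psi_2)$, where the real numbers
$\beta_a(t)$ solve $c_0e^{i\vt}(D\beta_1+i\beta_2)=b$. By \eqref{eq:tail}, the
leading tail of $\Theta$ is $be^{-Dx}$ at all times. We integrate over
$t\in[0,1]$ the identity
\begin{equation}\label{eq:Theta}
\la\Theta,F\ra=\la\Theta,\chi_X\T(v)\ra-\la\Theta,\T(\tv)\ra .
\end{equation}
By \eqref{eq:Flim} and \eqref{eq:kappa}, the integral of the left side tends to
$\kappa|b|^2+O(R^2)$.

Put $\Theta^\flat=b(1-\chi_y)e^{-Dx}$. Since $D\leq k$, \eqref{eq:tail} gives
$\|e^{kx}\chi_X(\Theta-\Theta^\flat)\|_{L^2}\lesssim1$. Also
$|\dot y|\lambda^{2k-D}\lesssim\dd$ by \eqref{eq:qdot}. Therefore
\[
\la\Theta,\chi_X\T(v)\ra
=\frac d{dt}\la\Theta^\flat,\bar ze^{2kx}\tv\ra+O(\dd),\qquad
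|\la\Theta^\flat,\bar ze^{2kx}\tv\ra|\lesssim R^{2k-D}.
\]
The first term on the right of \eqref{eq:Theta} thus contributes
$O(R^{2k-D})+o(1)$.

For the last term we use \eqref{eq:NL} and Lemma~\ref{lem:coer}(i) with
$\sigma=3D/4$. For $x\geq X+1$ we have $g=-S_q$, so the integral in
\eqref{eq:NL} is comparable to its part over $x\leq X+2$. Using also
$\omega\leq\lambda^\sigma e^{-\sigma x}$ and \eqref{eq:F}, we get
\[
|\la\Theta,\T(\tv)\ra|
\lesssim\lambda^{-D}(R/\lambda)^{2\sigma-D}\|\omega g\|_{L^2}^2
\lesssim R^{2\sigma-D}\big(\dd^2+R^{-2\sigma}\|F\|_{L^2}^2\big).
\]
By \eqref{eq:Flim} this contributes $O(R^D)+o(1)$. Letting $j\to\infty$, we
obtain $|b|^2\lesssim R^2+R^{2k-D}+R^D$. Now let $R\to0$.
\end{proof}

\subsection{The modulation estimate for $D>k$}

Assume that $D>k$, and that $N=1$ if $D<2k$. Fix exponents with
\begin{equation}\label{eq:exponents}
k<\gamma<D,\qquad \frac k{D+k}<\rho<\frac\gamma{D+\gamma}.
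\end{equation}
Put $c_1=2k-D$ if $D<2k$, and $c_1=\min\{2k\rho,4k^2/D\}$ if $D\geq2k$. Fix
$M>\max\{1,1/c_1,n/(2k\gamma)\}$.

A sequence of intervals $I=I_j\subset[-1,1]$ is \emph{controlled at level}
$\Lambda=\Lambda_j\to0$ if
\begin{equation}\label{eq:control}
\lambda(t)\lesssim\ell(t):=\Lambda+\operatorname{dist}(t,I)^M,\qquad
t\in[-2,2].
\end{equation}
Let $I^+$ be the $\Lambda^{1/M}$-neighborhood of $I$, on which
$\lambda\lesssim\Lambda$. Put
\[
R=e^X=\Lambda^\rho,\qquad \tau_0=\Lambda^{2k-m}.
\]
Since $2k^2/(D+k)>2k-D$, the inequalities \eqref{eq:exponents} give
\begin{equation}\label{eq:scales}
(\Lambda/R)^\gamma=o(R^D),\qquad \Lambda^{D-2k}R^{2k}=o(1),\qquad
R^{2k}\leq\Lambda^{c_1}\leq\tau_0 .
\end{equation}

We need two lemmas, which are proved in Section~\ref{sec:technical}.

\begin{lem}[Pointwise estimate]\label{lem:pointwise}
If $I$ is controlled at level $\Lambda$, then uniformly for $t\in I^+$, $x\leq0$
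and $\alpha\leq2k-1$,
\[
|\partial_x^\alpha(v-\phi)|\leq o(1)e^{Dx}+C\Lambda^\gamma e^{-\gamma x}.
\]
\end{lem}

\begin{lem}[Neck estimate]\label{lem:neck}
Let $D>k$ and $N\geq2$. If $\delta$ is small and $w\in\cN_\delta\cap H^{2k}$ has
parameters $q_l$, then for $2\leq l\leq N$,
\[
\|w\|_{C^{2k-1}[\bar y_l-2,\bar y_l+2]}
\lesssim\mu_l^{D/2}+e^{k\bar y_l}\dd(w),\qquad
\mu_l^D\lesssim e^{ky_l}\dd(w).
\]
\end{lem}

Define
\[
A_{aa'}=\la\Psi_a,\bar ze^{2kx}\Psi_{a'}\ra,\qquad
\cG(q)=c_0\kappa\,e^{Dy}\Re(e^{i\vt}\bar b).
\]
The matrix $A$ is finite because $D>k$. It satisfies
$A\xi\cdot\xi=\Re z\,\|e^{kx}(\xi_1\Psi_1+\xi_2\Psi_2)\|_{L^2}^2\gtrsim|\xi|^2$.

\begin{prop}[Modulation estimate]\label{prop:mod}
Let $I$ be controlled at level $\Lambda$, and fix $K\geq1$. Uniformly over
intervals $J=[t,t']\subset I$ with $|J|\leq K\tau_0$ on which
$\lambda\geq\Lambda/K$,
\[
A\big(q(t')-q(t)\big)=\int_t^{t'}\lambda^{-2k}\nabla\cG(q)\,ds+o(1).
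\]
\end{prop}

\begin{proof}
\textbf{Step 1. Localization.} Put $\tv=\chi_Xv$, $F=F_{\chi_X}(v)$ and
$\td=\dd(\tv)$. On $I^+$ we have $\|\tv-\sum_lS_{q_l}\|\to0$. By
Lemma~\ref{lem:pointwise} and \eqref{eq:scales}, on $I^+$,
\begin{equation}\label{eq:forced}
\bar ze^{2kx}\tv_t=\T(\tv)+F,\qquad
F=b[P,\chi_X]e^{Dx}+o(R^D)\mathbf 1_{[X,X+1]} .
\end{equation}

\textbf{Step 2. Static estimates on $I^+$.} If $N=1$, then $\cM=0$. If $N\geq2$,
then $D\geq2k$, and Lemma~\ref{lem:neck} gives
$\mu_l^{D-k}\lesssim\lambda^k\td$. Hence, with
$\theta=D/(2D-2k)\in(\frac12,1]$ and by Young's inequality,
\begin{equation}\label{eq:M}
\cM\lesssim(\Lambda^{2k}\td^2)^\theta\leq\Lambda^{4k^2/D}\td^2+\Lambda^{2k}.
\end{equation}

Let $\eta_l=\chi_{\bar y_l}-\chi_{\bar y_{l+1}}$, with the conventions
$\chi_{\bar y_1}=1$ and $\chi_{\bar y_{N+1}}=0$. Put $g_l=\eta_l\tv-S_{q_l}$ and
$F_l=F_{\eta_l}(\tv)$. By Lemma~\ref{lem:neck},
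$\|F_l\|_{L^2}\lesssim\lambda^k\td+\cM^{1/2}$. The function $\T(\tv)$ is
supported in $x\leq X+1$, so $\|\T(\tv)\|_{L^2}\lesssim R^k\td$. Apply
Lemma~\ref{lem:coer}(i) to $\eta_l\tv$, with $\sigma=0$ and with $\sigma=k$.
Using \eqref{eq:F} we obtain
\begin{equation}\label{eq:g}
\|g_l\|\lesssim R^k\td+\cM^{1/2},\qquad
\|(1+e^{x-y})^{-k}g_1\|_{L^2}\lesssim\lambda^k\td+\cM^{1/2}.
\end{equation}
The difference between $E(\tv)$ and $\sum_lE(\eta_l\tv)$ is an integral over the
necks, and it is $O(\lambda^{2k}\td^2+\cM)$ by Lemma~\ref{lem:neck}. Also
$|E(\eta_l\tv)-E(S)|\lesssim\|g_l\|^2$. So $\mathfrak e=E(\tv)-NE(S)$ satisfies
\begin{equation}\label{eq:e}
|\mathfrak e|\lesssim R^{2k}\td^2+\cM\lesssim\Lambda^{c_1}\td^2+\Lambda^{2k}.
\end{equation}

\textbf{Step 3. Dissipation.} By \eqref{eq:forced},
$\|e^{-kx}F\|_{L^2}\lesssim R^{D-k}$, and therefore
\begin{equation}\label{eq:edot}
\dot{\mathfrak e}\leq-\tfrac12\Re z\,\td^2+CR^{2D-2k}.
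\end{equation}
With \eqref{eq:e} this gives
$\dot{\mathfrak e}\leq-c\Lambda^{-c_1}|\mathfrak e|
+C(R^{2D-2k}+\Lambda^{2k-c_1})$ on $I^+$. We bound $\mathfrak e$ from above by
integrating forward from the left end of $I^+$, and from below by integrating
backward from the right end. The boundary values are bounded, and on $I$ they
are damped by the factor $\exp(-c\Lambda^{1/M-c_1})=O(\Lambda^{2k})$. Hence
$|\mathfrak e|\lesssim\Lambda^{c_1}R^{2D-2k}+\Lambda^{2k}$ on $I$. From now on
constants may depend on $K$. Integrating \eqref{eq:edot} over $J$, we find
\[
\int_J\td^2\lesssim\tau_0R^{2D-2k}+\Lambda^{2k}.
\]
It follows that for some $c>0$,
\begin{equation}\label{eq:small}
(R/\Lambda)^{3k-m}\int_J\td^2+\Lambda^{-2k}\int_J\cM\lesssim\Lambda^c .
\end{equation}
Indeed, the first term is
$O(R^{D+k}\Lambda^{-k}+R^{3k-m}\Lambda^{m-k})$, and $\rho(D+k)>k$. The second
term is present only if $N\geq2$. Then $\tau_0=1$, and \eqref{eq:M} and
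H\"older's inequality give
\[
\int_J\cM\lesssim\Lambda^{\frac{kD}{D-k}+\rho D}+\Lambda^{4k\theta}.
\]
Here $4k\theta>2k$ and $\frac{kD}{D-k}+\rho D>\frac{2kD^2}{D^2-k^2}>2k$.

\textbf{Step 4. The corrected parameters.} Write $\tv=S_q+g$, and put
\[
B_a=\la e^{2k(x-y)}\psi_a,\bar zg\ra,\qquad
\cB=\int e^{2k(x-y)-D|x-y|}|g|\,dx .
\]
By \eqref{eq:forced}, \eqref{eq:tail} and \eqref{eq:kappa},
$\la\psi_a,F\ra=\partial_{q_a}\cG(q)+o(\lambda^D)$. Pair \eqref{eq:forced} with
$\lambda^{-2k}\psi_a$ and use $\tv_t=\sum_a\dot q_a\psi_a+g_t$. This gives
\begin{equation}\label{eq:law}
\frac d{dt}(Aq+B)=\lambda^{-2k}\nabla\cG(q)+o(\lambda^{D-2k})
+O\Big(\lambda^{-2k}\sum_a|\la\psi_a,\T(\tv)\ra|+|\dot q|\cB\Big).
\end{equation}
The integral over $J$ of the term $o(\lambda^{D-2k})$ is
$o(\Lambda^{D-m})=o(1)$. For $x\geq X+1$ we have $g=g_1=-S_q$. Since $D>k$, the
integral defining $\cB$ and the integral in \eqref{eq:NL} are comparable to
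their parts over $x\leq X+2$.

We have $|B|\lesssim\cB$, and we claim that $\cB\to0$ uniformly on $J$. For
$x\geq y$, Lemma~\ref{lem:pointwise} gives
$|g|\lesssim e^{Dx}+e^{-\gamma(x-y)}$. The first of these terms contributes
$O(\Lambda^{D-2k}R^{2k})=o(1)$. The second is integrable against the weight,
because $\gamma>k>2k-D$. For $x\leq y$, $g$ is bounded. As $g(\cdot+y)\to0$
locally uniformly, the claim follows by dominated convergence.

\textbf{Step 5. The error terms.} By \eqref{eq:F},
\[
\la\psi_a,\T(\tv)\ra=\la\psi_a,\T(S_q+g_1)\ra
+\la\psi_a,F_1+(1-\eta_1)\T(\tv)\ra .
\]
The last term vanishes if $N=1$. Otherwise its integrand is supported in
$x\leq\bar y_2+1$, and the term is
$O(\mu_2^{D/2}(\lambda^k\td+\cM^{1/2}))$. For the first term we use
\eqref{eq:NL} and the second bound in \eqref{eq:g}. Thus
\[
|\la\psi_a,\T(\tv)\ra|\lesssim(R/\lambda)^{2k-m}(\lambda^{2k}\td^2+\cM).
\]
The function $g-g_1=(1-\eta_1)\tv$ contributes $O(\cM^{1/2})$ to $\cB$. By the
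Cauchy--Schwarz inequality and the first bound in \eqref{eq:g},
\[
\cB\lesssim|\log\Lambda|\,(R/\lambda)^{2k-m}(R^k\td+\cM^{1/2}).
\]
Also $|\dot q|\lesssim\lambda^{-k}\td$ by \eqref{eq:qdot}. Since $\cM=0$ unless
$m=2k$, the last term of \eqref{eq:law} is at most
\[
C|\log\Lambda|\big((R/\Lambda)^{3k-m}\td^2+\Lambda^{-2k}\cM\big).
\]
By \eqref{eq:small} its integral over $J$ tends to zero. Integrating
\eqref{eq:law} completes the proof.
\end{proof}

\subsection{Proof of the rigidity statements}

\begin{proof}[Proof of Proposition~\ref{prop:rigid} for $D>k$]
Let $t_j$ maximize $\lambda(t)^{1/M}-|t|$ on $[-2,2]$, and put
$\Lambda=\lambda(t_j)$. Then $t_j\to0$, $\Lambda\geq\lambda(0)$, and
\begin{equation}\label{eq:pick}
\lambda(t)^{1/M}\leq\Lambda^{1/M}+|t|-|t_j|\leq\Lambda^{1/M}+|t-t_j|,\qquad
t\in[-2,2].
\end{equation}

(i) Suppose that $b\neq0$. By \eqref{eq:pick}, the interval
$I=\{|t-t_j|\leq\Lambda^{1/M}\}$ is controlled at level $\Lambda$. Also
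$\tau_0=\Lambda^{c_1}=o(\Lambda^{1/M})$. Put
\[
\hat q_j(s)=(\hat y_j,\hat\vt_j)(s)=q(t_j+\tau_0s)-(\log\Lambda,0).
\]
By \eqref{eq:pick}, $\hat y_j\leq o(1)$ on bounded sets of $s$. Along a
subsequence, $\hat q_j(0)\to(0,\vt_0)$ modulo $2\pi$ in the phase. Let
$\hat q=(\hat y,\hat\vt)$ be the maximal solution of
\begin{equation}\label{eq:ODE}
A\hat q'=e^{-2k\hat y}\nabla\cG(\hat q),\qquad \hat q(0)=(0,\vt_0).
\end{equation}
By Proposition~\ref{prop:mod}, $\hat q_j$ satisfies the integral form of this
equation up to $o(1)$, as long as $|s|$ is bounded and $\hat y_j$ is bounded
below. The vector field is bounded and Lipschitz wherever $\hat y$ is bounded.
By Gronwall's inequality and a continuity argument, $\hat q_j\to\hat q$ on
compact subintervals of the lifespan of $\hat q$. Hence $\hat y\leq0$ on this
whole lifespan, and in particular $\cG(\hat q)$ is bounded.

Since $b\neq0$, we have $|\nabla\cG(\hat q)|\sim e^{D\hat y}$. Therefore
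\[
\frac d{ds}\cG(\hat q)=e^{2k\hat y}A\hat q'\cdot\hat q'
\gtrsim e^{(2D-2k)\hat y}.
\]
So $\cG(\hat q(s_0))\neq0$ for some $s_0$. Suppose that this value is positive.
For $s\geq s_0$ we have $e^{D\hat y}\gtrsim\cG(\hat q(s_0))$, so $\hat y$ is
bounded. The solution then exists for all $s\geq s_0$, and $\cG(\hat q)$ grows
at least linearly, a contradiction. If the value is negative, the same argument
applies for $s\leq s_0$.

(ii) The assumption on $\lambda$ implies $t_j\leq0$. Together with
\eqref{eq:pick} it gives $\lambda\leq\Lambda$ on $[t_j,2]$. So $I=[t_j,1]$ is
controlled at level $\Lambda$. Here $\cG=0$ and $\tau_0=1$. By
Proposition~\ref{prop:mod} with $K=2$, we have $\lambda=(1+o(1))\Lambda$ on the
maximal subinterval $[t_j,t']\subset I$ on which $\lambda\geq\Lambda/2$. Hence
$t'=1$ for large $j$. We conclude using $\lambda(1)\leq\lambda(0)\leq\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}, except for existence]
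By Theorem~\ref{thm:res} it suffices to exclude $N\geq2$. Suppose that $N\geq2$.
Take $t_j\to T_+$, and put
\begin{equation}\label{eq:rescale}
v_j(t,x)=v(t_j+e^{2kx_j}t,x+x_j),\qquad t\in[-2,2],
\end{equation}
with $x_j=y_{N-1}(t_j)$. Since $e^{2kx_j}=o(\tau(t_j))$, these solutions are
well defined and their dissipation tends to zero. Also
$v^*(\cdot+x_j)\to0$ in $H^k(-\infty,X)$ for every $X$.

Along a subsequence, $v_j(0)\rightharpoonup\phi=e^{i\vt_0}S$. By
\eqref{eq:energy}, $v_j(t)\to\phi$ in $L^2_{\mathrm{loc}}$ uniformly in $t$. So,
uniformly in $t$, exactly one of the rescaled bubbles converges to $\phi$, and
the others escape to $x=\pm\infty$. The scales are continuous and separated, so
the index of this bubble does not depend on $t$, and it equals $N-1$. Thus the
$N$-th bubble escapes to $-\infty$, and those with index below $N-1$ escape to
$+\infty$. Hence $v_j$ is a concentrating sequence with one bubble and
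background $\phi\neq0$. This contradicts Proposition~\ref{prop:rigid}(i).
\end{proof}

\begin{proof}[Proof of global existence in Theorem~\ref{thm:high}]
Suppose that $T_+<\infty$. By Theorem~\ref{thm:res}, $N\geq1$, and the positive
continuous function $h(t)=\lambda_1(t)^{2k}/(T_+-t)$ tends to zero. Choose
$t_j\to T_+$ such that $h\leq h(t_j)$ on $[t_j,T_+)$. Define $v_j$ by
\eqref{eq:rescale} with $e^{2kx_j}=(T_+-t_j)/3$. This is a concentrating
sequence with $N$ bubbles and background zero. Its largest scale satisfies
$\lambda(t)^{2k}\leq(1-t/3)\lambda(0)^{2k}$ on $[0,2]$, contrary to
Proposition~\ref{prop:rigid}(ii).
\end{proof}

\section{Trapped solutions}

In this section $n>2k$ is arbitrary and $N\geq2$ is fixed.

\begin{prop}\label{prop:trapped}
For every small $\delta>0$ there is a solution, whose initial datum is a linear
combination of $N$ bubbles, such that $v(t)\in\cN_\delta$ for all
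$t\in[0,T_+)$.
\end{prop}

\begin{proof}[Proof of the existence statements in Theorems~\ref{thm:low} and
\ref{thm:high}]
The solution in Proposition~\ref{prop:trapped} is bounded. For small $\delta$ it
satisfies $|\int|v(t)|^{p+1}-N\mm|\leq\mm/2$ at all times. If it is global,
Theorem~\ref{thm:res} therefore decomposes it into exactly $N$ bubbles. For
$n<6k$ we have shown that this is impossible, so $T_+<\infty$. For $n\geq6k$ we
have shown that the solution is global, so it is the required tree. For $N=1$
take $u=W$.
\end{proof}

To prove the proposition, we first show that leaving $\cN_\delta$ costs a
definite amount of energy.

\begin{lem}[Trapping]\label{lem:trap}
For every $\delta>0$ there is $\eps_0\in(0,\delta)$ with the following property.
If $v(0)\in\cN_{\eps_0}$ and $E(v(t_1))\geq NE(S)-\eps_0$, then
$v(t)\in\cN_\delta$ on $[0,t_1]$.
\end{lem}

\begin{proof}
Otherwise there are solutions $v_j$ with $v_j(0)\in\cN_{o(1)}$ that leave
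$\cN_\delta$ for the first time at $t_j$, with $E(v_j(t_j))\geq NE(S)-o(1)$.
They are uniformly bounded on $[0,t_j]$, and $\int_0^{t_j}\dd(v_j)^2\to0$.

Let $s_j\in[0,t_j]$, and consider a profile of $v_j(s_j)$ with translations
$x_j$. If $e^{2kx_j}\leq s_j$ along a subsequence, the profile is a bubble by
Lemma~\ref{lem:stat}. Otherwise \eqref{eq:energy} shows that it is also a
profile of $v_j(0)$, so it is again a bubble. By \eqref{eq:profile}, the distance
from $\int|v_j(s)|^{p+1}$ to $\mm\mathbb Z$ therefore tends to zero uniformly on
$[0,t_j]$. By continuity, this integral is $N\mm+o(1)$ throughout. So the
decomposition \eqref{eq:profile} of $v_j(t_j)$ has $N$ bubbles, and
\[
NE(S)+\tfrac12\|g_j\|^2+o(1)=E(v_j(t_j))\leq E(v_j(0))=NE(S)+o(1).
\]
Hence $v_j(t_j)\in\cN_{o(1)}$, a contradiction.
\end{proof}

For small $\delta$, the implicit function theorem writes each $v\in\cN_\delta$
as
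\[
v=\sum_{l=1}^Na_lS_l+g,\qquad S_l=S(\cdot-y_l),\qquad a_l\in\C,
\]
where $\la Pg,h\ra=0$ for $h=S_l,\,iS_l,\,a_lS_l'$ and all $l$. Indeed, the
Jacobian of these conditions is close to a block diagonal Gram matrix. The
parameters are unique among those close to the ones in the definition of
$\cN_\delta$. They depend continuously on $v$, and $||a_l|-1|+\|g\|\to0$ as
$\delta\to0$. Put
\[
\Pi(v)=\frac{\bar a_1}{|a_1|}(a_1,\dots,a_N)\in\R\times\C^{N-1},\qquad
a^*=(1,-1,\dots,(-1)^{N-1}).
\]

\begin{lem}[Energy of alternating trees]\label{lem:alt}
If $\delta$ is small, $v\in\cN_\delta$ and $\Pi(v)=a^*$, then $E(v)\geq NE(S)$.
\end{lem}

\begin{proof}
Here $o(1)$ refers to $\delta\to0$. After a rotation, $v=U+g$ with
$U=\sum_l(-1)^{l-1}S_l$. Let $J_l$ be the interval on which $S_l$ is the largest
of the $N$ functions. For $l\neq l'$ we have $S_lS_{l'}\lesssim\cM$. On $J_l$,
for small $\eps>0$,
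\[
S_l^{p-1}S_{l'}^2+S_lS_{l'}^p\lesssim(S_lS_{l'})^{1+\eps}S_l^{p-1-2\eps},
\]
so the integral of the left side over $J_l$ is $o(\cM)$. On $J_l$ we expand
$|U|^{p+1}$ and $f(U)$ around $(-1)^{l-1}S_l$. Using also
$\la PS_l,S_{l'}\ra=\int S_l^pS_{l'}$, we obtain
\[
E(U)=NE(S)-\sum_{l<l'}(-1)^{l+l'}\int S_l^pS_{l'}+o(\cM),\qquad
\|\T(U)\|_{L^2}^2=o(\cM).
\]
Since $\int S_l^pS_{l'}\sim e^{-D|y_l-y_{l'}|}$, consecutive pairs dominate.
Hence $E(U)\geq NE(S)+c\cM$.

Next, $\la f'(U)g,g\ra\leq(1-c/2)\|g\|^2$ for small $\delta$, with $c$ as in
Lemma~\ref{lem:coer}(ii). To see this, take a sequence with $\delta\to0$,
normalize $\|g\|=1$, and let $g^l$ be weak limits of $g(\cdot+y_l)$. They
satisfy the conditions of Lemma~\ref{lem:coer}(ii), and
$\sum_l\|g^l\|^2\leq1$. Moreover
$\la f'(U)g,g\ra\to\sum_l\la f'(S)g^l,g^l\ra\leq1-c$.

Taylor's formula now gives
\[
E(U+g)\geq NE(S)+c'(\cM+\|g\|^2)-o(\cM^{1/2})\|g\|\geq NE(S).\qedhere
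\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trapped}]
Take $\delta$ as in Lemma~\ref{lem:alt} and $\eps_0$ as in
Lemma~\ref{lem:trap}. For small $\eta>0$ and large $Y$, let
\[
\Omega=\{a\in\R\times\C^{N-1}:|a_1-1|\leq\eta,\ ||a_l|-1|\leq\eta
\text{ for }l\geq2\}.
\]
For $a\in\Omega$ let $v_a$ be the solution with
$v_a(0)=\sum_la_lS(\cdot+lY)\in\cN_{\eps_0}$. Then $\Pi(v_a(0))=a$.

For $s$ near $1$ we have $E(sS)\leq E(S)-c(s-1)^2$. Also
$E(v_a(0))\to\sum_lE(|a_l|S)$ as $Y\to\infty$, uniformly in $a$. So we can fix
$\eta$, then $\eps=c\eta^2/2<\min\{\eps_0,E(S)\}$, and then $Y$, such that
\[
E(v_a(0))<E_*:=NE(S)-\eps\qquad\text{for }a\in\partial\Omega .
\]

Suppose that for every $a\in\Omega$ there is a first time $t(a)$ in the lifespan
of $v_a$ at which $E(v_a(t(a)))\leq E_*$. Since $E_*>E(S)$, no stationary
solution has energy $E_*$. By \eqref{eq:energy}, the energy cannot equal $E_*$
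on a time interval. Hence $t(a)$ is continuous, and it vanishes on
$\partial\Omega$. By Lemma~\ref{lem:trap}, $v_a(t)\in\cN_\delta$ for
$t\leq t(a)$. Thus
\[
a\mapsto\Pi\big(v_a(s\,t(a))\big),\qquad s\in[0,1],
\]
is a homotopy that starts from the identity and fixes $\partial\Omega$. The
point $a^*$ is interior to $\Omega$. By the homotopy invariance of the Brouwer
degree, $\Pi(v_a(t(a)))=a^*$ for some $a$. This contradicts
Lemma~\ref{lem:alt}, because $E_*<NE(S)$.

So some $v_a$ has energy larger than $E_*$ during its whole lifespan. By
Lemma~\ref{lem:trap} it stays in $\cN_\delta$.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:pointwise} and \ref{lem:neck}}
\label{sec:technical}

\begin{proof}[Proof of Lemma~\ref{lem:pointwise}]
We return to $u=r^{-D}v$ and $\Phi=r^{-D}\phi$ on $\R^n$. Note that
$|u|\lesssim r^{-D}$.

\textbf{Step 1. Kernel bounds.} The kernel of $e^{-sz(-\Delta)^k}$ is
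$\mathcal K_s=s^{-n/2k}\mathcal K_1(s^{-1/2k}\,\cdot)$, and $\mathcal K_1$ is a
Schwartz function because $\Re z>0$. Hence, for $0\leq a<n$,
\begin{equation}\label{eq:kernel}
|\nabla^\alpha\mathcal K_s|*|\cdot|^{-a}\lesssim s^{-\alpha/2k}(r+s^{1/2k})^{-a}.
\end{equation}
For $r\leq1$ and $\alpha\leq2k-1$ this yields
\begin{equation}\label{eq:k1}
r^\alpha\int_0^4|\nabla^\alpha\mathcal K_s|*|\cdot|^{-a}\,ds\lesssim
\begin{cases}1,&0\leq a<2k,\\ r^{2k-a},&2k<a<n.\end{cases}
\end{equation}
Put $a_0=D+\gamma+2k$, so that $2k<a_0<n$. Since $M\gamma>n/2k$ and
$\|\nabla^\alpha\mathcal K_s\|_{L^\infty}\lesssim s^{-(n+\alpha)/2k}$, for
$\eps\leq1$ we also have
\begin{equation}\label{eq:k2}
r^\alpha\int_0^4s^{M\gamma}|\nabla^\alpha\mathcal K_s|*
\big(\mathbf 1_{|\cdot|\leq\eps}|\cdot|^{-a_0}\big)ds\lesssim\eps^{n-a_0}.
\end{equation}
We will use the inequality
$\ell(t-s)^\gamma\lesssim\ell(t)^\gamma+s^{M\gamma}$.

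\textbf{Step 2. A first bound.} Fix $0<\eta<2k/(p+1)$, so that $\eta+2k<n$. Let
\[
\varpi(t,r)=r^{-\eta}+\ell(t)^\gamma r^{-D-\gamma},\qquad
\mathcal A=\sup_{|t|\leq2,\ 0<r\leq1}\frac{|u|}{\varpi}.
\]
For each $j$, $\mathcal A$ is finite. Let $\delta>0$. By \eqref{eq:conc} there
are $K$ and $r_0\leq1$ such that, for large $j$, $|v|\leq\delta$ when
$K\lambda(t)\leq r\leq r_0$. In that region
$|f(u)|\leq\delta^{p-1}r^{-2k}|u|$. Elsewhere we use
$|f(u)|\lesssim r^{-D-2k}$ and \eqref{eq:control}. This gives
\[
|f(u)|\leq(\delta^{p-1}\mathcal A+C_\delta)\,r^{-2k}\varpi\,
\mathbf 1_{r\leq1}+C_\delta .
\]
Apply Duhamel's formula from the time $-2$. By \eqref{eq:kernel}, the free term
is $O((r+(t+2)^{1/2k})^{-D})$. For $r\leq1$ this is $O(\varpi)$, because
$\ell(t)\gtrsim1$ when $t\leq-3/2$. By \eqref{eq:k1} and \eqref{eq:k2} with
$\alpha=0$ and $\eps=1$,
\[
\mathcal A\leq C\delta^{p-1}\mathcal A+C_\delta ,
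\]
with $C$ independent of $\delta$. Taking $\delta$ small gives
$\mathcal A\lesssim1$. We use this bound where $r^{-\eta}$ is the larger term of
$\varpi$. Where the other term is larger, we combine it with
$|u|^{p-1}\lesssim r^{-2k}$. We obtain
\begin{equation}\label{eq:fu}
|f(u(t))|\lesssim r^{-p\eta}+\ell(t)^\gamma r^{-a_0},\qquad r\leq1 .
\end{equation}

\textbf{Step 3. Convergence.} Let $t\in I^+$, so that $t\geq-3/2$ and
$\ell(t)\lesssim\Lambda$. We have
\[
u(t)-\Phi=\mathcal K_{t+2}*(u(-2)-\Phi)
+z\int_0^{t+2}\mathcal K_s*\big(f(u(t-s))-f(\Phi)\big)ds .
\]
The function $u(-2)-\Phi$ is $O(r^{-D})$ and tends to zero pointwise away from
the origin. So the first term and its derivatives tend to zero uniformly for
$r\leq1$. Fix $\eps\in(0,1)$. On $r\geq\eps$, $f(u)-f(\Phi)\to0$ uniformly, by
\eqref{eq:conc} and the decay at infinity. On $r\leq\eps$, \eqref{eq:fu} gives
\[
|f(u(t-s))-f(\Phi)|\lesssim\eps^\eta r^{-(p+1)\eta}+\Lambda^\gamma r^{-a_0}
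+s^{M\gamma}r^{-a_0}.
\]
By \eqref{eq:k1} and \eqref{eq:k2}, for $r\leq1$ and $\alpha\leq2k-1$,
\[
r^\alpha|\nabla^\alpha(u(t)-\Phi)|\leq o(1)+C(\eps^\eta+\eps^{n-a_0})
+C\Lambda^\gamma r^{-D-\gamma},
\]
with $C$ independent of $\eps$. Since $\eps$ is arbitrary, multiplying by $r^D$
proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:neck}]
Write $\dd=\dd(w)$, which we may assume finite. Here $o(1)$ refers to
$\delta\to0$.

\textbf{Step 1. Shape of the necks.} Fix $\max\{k,D/p\}<\beta'<\beta<D$, and put
$V_\beta=\sum_le^{-\beta|x-y_l|}$. We have $w=\Gamma*(f(w)-\T(w))$, and $w$ is
small outside fixed neighborhoods of the points $y_l$. Since $\beta>k$, the
Cauchy--Schwarz inequality gives
$e^{-\beta|\cdot|}*|\T(w)|\lesssim e^{kx}\dd$. So \eqref{eq:absorb} yields
$|w|\lesssim V_\beta+e^{kx}\dd$.

Let $h=f(w)-\sum_lf(S_{q_l})$. Then $\|h\|_{L^\infty}=o(1)$. As $w$ is bounded,
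also $|h|\lesssim V_\beta^p+e^{kx}\dd$. Interpolating,
$|h|\leq o(1)V_{\beta'}^p+Ce^{kx}\dd$. Since
$w-\sum_lS_{q_l}=\Gamma*(h-\T(w))$ and $p\beta'>D$,
\begin{equation}\label{eq:shape}
\Big|\partial_x^\alpha\Big(w-\sum_lS_{q_l}\Big)\Big|\leq o(1)V_D+Ce^{kx}\dd,
\qquad\alpha\leq2k-1 .
\end{equation}
Near $\bar y_l$ we have $V_D\lesssim\mu_l^{D/2}$. This proves the first
estimate.

\textbf{Step 2. Flux through a neck.} The second estimate is invariant under
translations. So let $\bar y_l=0$, and write $\mu=\mu_l$, so that
$e^{y_l}=\mu^{1/2}$. We may assume that $\mu^{k/2}\dd\leq\mu^D$. Then
$\dd=o(\mu^{D/2})$, because $D>k$. By \eqref{eq:shape}, in $C^{2k-1}[-2,2]$,
\[
w=c_0\mu^{D/2}\big(e^{i\vt_l}e^{-Dx}+e^{i\vt_{l-1}}e^{Dx}+o(1)\big).
\]
Let $Y$ be either multiplication by $i$ or $\partial_x$. Both operators are
antisymmetric and commute with $P$. Hence
\[
2\la Pw,\chi Yw\ra=-\la[P,\chi]w,Yw\ra-\la[Y,\chi]w,Pw\ra .
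\]
The last term is $o(\mu^D)$, since $Pw=f(w)-\T(w)$ and $[Y,\chi]$ is either $0$
or $\chi'$. Also $\la f(w),\chi Yw\ra$ is either $0$ or
$-\frac1{p+1}\int\chi'|w|^{p+1}=o(\mu^D)$. With $\varphi=\vt_{l-1}-\vt_l$,
formula \eqref{eq:kappa} therefore gives
\begin{align*}
\la\T(w),\chi iw\ra&=\kappa c_0^2\mu^D(\sin\varphi+o(1)),\\
\la\T(w),\chi w_x\ra&=-D\kappa c_0^2\mu^D(\cos\varphi+o(1)).
\end{align*}
On the other hand, by \eqref{eq:shape} and $D>k$, both left sides are at most
\[
\dd\,\|e^{kx}(|w|+|w_x|)\|_{L^2(x\leq1)}\lesssim\dd(\mu^{k/2}+\dd)
=\mu^{k/2}\dd+o(\mu^D).
\]
Since $|\sin\varphi|+|\cos\varphi|\geq1$, we conclude that
$\mu^D\lesssim\mu^{k/2}\dd$.
\end{proof}

\end{document}
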